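\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cM{\mathcal{M}}
\def\ONE{\mathbf{1}}
\def\eps{\varepsilon}
\def\Sol{\mathrm{Sol}}

\begin{document}

\title[Riesz transforms without volume doubling]
{Riesz transforms associated to diffusion operators without volume doubling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 42B20, 58J35, 46E35; Secondary 31C25, 43A80, 47D07}

\keywords{Dirichlet spaces, gradient estimates, heat semigroup, Riesz transform,
Sobolev spaces, solvable groups, Triebel-Lizorkin spaces}

\begin{abstract}
Let $L$ be the Laplacian of a complete Riemannian manifold or, more generally,
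the generator of a symmetric diffusion with a carr\'e du champ.
It is shown that the bound $\|\nabla e^{-tL}g\|_\infty\le Kt^{-1/2}\|g\|_\infty$ alone implies that
the Riesz transform $\nabla L^{-1/2}$ is bounded on $L^p$ for all $2\le p<\infty$,
with a norm controlled by $p$ and $K$.
No doubling condition, Poincar\'e inequality, Gaussian bound or curvature bound is assumed.
An inhomogeneous version is obtained from the same bound for small times.
As an application, the Riesz transform on the group $\Sol$,
which has exponential growth and no spectral gap, is bounded on $L^p$ for $2\le p<\infty$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Frazier-Jawerth theory of Besov and Triebel-Lizorkin spaces has been carried over in \cite{KP,GKKP1,GKKP2}
to a self-adjoint operator $L\ge0$ on a doubling space, under Gaussian and H\"older bounds on the heat kernel.
These spaces are defined by the spectral calculus of $L$,
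and one wants to know when they measure smoothness in the geometric sense.
The basic case is the space $\dot F^1_{p2}(L)$, whose norm is equivalent to $\|L^{1/2}u\|_p$.
It embeds in the Sobolev space defined by the gradient exactly when
\begin{equation}\tag{$R_p$}
\|\nabla u\|_p\le c\|L^{1/2}u\|_p,
\end{equation}
that is, when the Riesz transform $\nabla L^{-1/2}$ is bounded on $L^p$.
For $p>2$ this can fail even in the setting of \cite{GKKP2}, so some control of the gradient must be assumed.
The aim of this article is to prove that one scale invariant $L^\infty$ estimate suffices,
and that every hypothesis on the geometry of the space can then be dropped.

Our assumptions are the following two.

\smallskip

I. $M$ is a locally compact separable metric space, $\mu$ is a Radon measure of full support,
and $(\cE,\cF)$ is a strongly local regular Dirichlet form on $L^2(M,\mu)$ with a carr\'e du champ $\Gamma$:
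$$
\cE(v,w)=\int_M\Gamma(v,w)\,d\mu,\qquad |\nabla v|:=\Gamma(v,\bar v)^{1/2}.
$$
The associated non-negative self-adjoint operator is denoted by $L$, so that $\cF=D(L^{1/2})$.
This covers all weighted Riemannian manifolds, sub-Laplacians, and divergence form operators with real symmetric coefficients.

\smallskip

II. There exist $K\ge1$ and $0<T\le\infty$ such that for all finite $t\in(0,T]$
\begin{equation}\label{G}
\|\nabla(I+tL)^{-1}g\|_\infty\le Kt^{-1/2}\|g\|_\infty,\qquad g\in L^2\cap L^\infty.
\end{equation}

\smallskip

For $p=\infty$ or finite $p$ consider also the heat semigroup estimate
\begin{equation}\tag{$G_p$}
\|\nabla e^{-tL}g\|_p\le Ct^{-1/2}\|g\|_p.
\end{equation}
If $(G_\infty)$ holds for $t\le T$, then \eqref{G} holds with $K=1\vee3C$,
because $(I+tL)^{-1}=\int_0^\infty e^{-s}e^{-stL}ds$.
For $T=\infty$ condition \eqref{G} is equivalent to the Landau inequality
$\|\nabla v\|_\infty^2\le c\|v\|_\infty\|Lv\|_\infty$.

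The study of $(R_p)$ on complete manifolds was initiated by Strichartz \cite{Str}.
Bakry \cite{Ba} proved $(R_p)$ for $1<p<\infty$ when the Ricci curvature is non-negative.
Coulhon and Duong \cite{CD1} obtained the range $1<p\le2$ under doubling and a Gaussian upper bound,
and showed that these do not suffice for $p>2$.
For $1<p<\infty$ the estimate $(G_p)$ is necessary for $(R_p)$.
Conversely, Auscher, Coulhon, Duong, and Hofmann \cite{ACDH} proved that for $2<p_0\le\infty$
\begin{equation}\label{question}
(G_{p_0})\ \Longrightarrow\ (R_p)\quad\hbox{for } 2<p<p_0,
\end{equation}
provided the doubling condition and the Poincar\'e inequality hold.
Whether \eqref{question} is true on every manifold is a question that goes back to \cite{CD2,ACDH}.
The Poincar\'e inequality was later weakened, or removed when $p_0$ is large, see \cite{CJKS,Ji},
but doubling and Gaussian bounds were kept.
Without doubling, the results known to us for $p>2$ rely on one of three things:
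curvature or pointwise domination of the gradient \cite{Ba,CD2},
a spectral gap \cite{Lo,ACDH},
or the special structure of certain solvable groups \cite{Ma,MP,LM}.

Our main result is that \eqref{question} holds for $p_0=\infty$ in complete generality.
More precisely, Conditions I and II imply
$$
\|\nabla u\|_p\le c(p,K)\,\|(L+T^{-1})^{1/2}u\|_p,\qquad 2\le p<\infty,
$$
see Theorems~\ref{thm:inhom} and \ref{thm:hom}.
The constant involves no dimension.
As a consequence we obtain $(R_p)$, $2\le p<\infty$, on the group $\Sol$ (Theorem~\ref{thm:Sol}),
to which none of the results above applies and for which we know of no earlier proof.
We do not settle \eqref{question} for finite $p_0$, and we do not treat $(R_p)$ for $p<2$.

The new ingredient is a substitute for the Poincar\'e inequality.
That inequality is normally used to make a function $w$ small on a ball by subtracting a constant.
We pass instead from $w$ to $ae^{iw/a}$, which has size $a$ everywhere and a gradient of the same length as that of $w$.
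The price is a quadratic term $|\nabla w|^2/a$ in the equation,
and this is handled by maximal estimates that need no kernel bounds.
The remaining tools are classical.
The argument is organized as a good-$\lambda$ inequality in the manner of \cite{BG,ACDH},
and the Lipschitz stopping scale in Lemma~\ref{lem:B} is modeled on the sawtooth regions of \cite{DJK}.

Section~\ref{sec:background} collects the facts that we quote.
The maximal estimates are proved in Section~\ref{sec:maximal}.
Section~\ref{sec:inhom} contains the proof of the main result for $T<\infty$,
and Section~\ref{sec:hom} deduces the case $T=\infty$.
The group $\Sol$ is treated in Section~\ref{sec:Sol},
with some estimates for Brownian motion deferred to the appendix, Section~\ref{sec:appendix}.

\smallskip

\noindent
{\em Notation}:
We write $\|\cdot\|_p$ for the norm of $L^p(M,\mu)$ and $\ONE_F$ for the indicator of $F$.
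Pointwise statements hold almost everywhere, and the index $j$ runs over $0,1,2,\dots$.
The letter $c$ stands for positive constants that may change from line to line.
Also, $a\wedge b$ and $a\vee b$ are the minimum and the maximum of $a$ and $b$, and $a_+:=a\vee0$.

\section{Background}\label{sec:background}

\subsection{Calculus with the carr\'e du champ}

For the following rules see \cite[Chapter~I]{BH} and \cite[\S3.2]{FOT}.
The map $v\mapsto|\nabla v|$ is a pointwise seminorm and $|\Gamma(v,w)|\le|\nabla v||\nabla w|$.
The space $\cF\cap L^\infty$ is an algebra on which the Leibniz rule holds.
The rule remains valid if a constant, whose gradient is zero by convention, is added to one factor.
If $v,w\in\cF$ are real, then $|\nabla(v\vee w)|\le|\nabla v|\vee|\nabla w|$.
If moreover $\phi$ is Lipschitz and piecewise $C^1$ with $\phi(0)=0$,
then $\phi(v)\in\cF$ and $\Gamma(\phi(v),w)=\phi'(v)\Gamma(v,w)$.

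Let $w\in D(L)$ be real with $w,|\nabla w|\in L^\infty$,
and let $\phi\in C^2(\R)$ be complex-valued with $\phi(0)=0$.
Then $\phi(w)\in D(L)$ and
\begin{equation}\label{chain}
L\phi(w)=\phi'(w)Lw-\phi''(w)|\nabla w|^2.
\end{equation}
Indeed, $\cE(\phi(w),\xi)=\cE(w,\phi'(w)\xi)-\int\xi\phi''(w)|\nabla w|^2d\mu$ for $\xi\in\cF\cap L^\infty$.

\subsection{Resolvents}

Replacing $\cE$ by $T\cE$ turns a finite $T$ into $1$ and does not change $K$.
{\em Until the end of Section~\ref{sec:inhom} we therefore assume that \eqref{G} holds with $T=1$.}
Set
$$
R_j:=(I+4^{-j}L)^{-1},\qquad D_jg:=2^{-j}|\nabla R_jg|.
$$
Each $R_j$ preserves positivity and is a contraction on every $L^r$, $1\le r\le\infty$.
Each $D_j$ is sublinear. By the spectral theorem
\begin{equation}\label{D-2}
\|D_jg\|_2\le\|g\|_2,\qquad \sum_j\|D_jg\|_2^2\le c\|g\|_2^2.
\end{equation}
From \eqref{G} and the Marcinkiewicz theorem we get, for $g\in L^2$ and $2\le q<\infty$,
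\begin{equation}\label{D-q}
\|D_jg\|_\infty\le K\|g\|_\infty,\qquad \|D_jg\|_q\le c_qK\|g\|_q.
\end{equation}

\subsection{Maximal inequality and multipliers}

Let $\cM g:=\sup_jR_j|g|$.
Each $R_j$ is an average of the ergodic means $t^{-1}\int_0^te^{-sL}ds$.
Hence the Hopf-Dunford-Schwartz theorem \cite[\S VIII.7]{DS} gives
\begin{equation}\label{max}
\mu\{\cM g>\sigma\}\le c\sigma^{-1}\|g\|_1,\qquad \|\cM g\|_r\le c_r\|g\|_r,\quad 1<r<\infty.
\end{equation}

We also use the multiplier theorem of Stein \cite{St} and Cowling \cite{Co}.
If $m$ is bounded and holomorphic in the sector $|\arg z|<3\pi/4$ and $m(0):=0$, then
\begin{equation}\label{mult}
\|m(L)g\|_q\le c_q\sup|m|\,\|g\|_q,\qquad 1<q<\infty.
\end{equation}
The constants in \eqref{max} and \eqref{mult} depend only on the exponents.

\section{Maximal estimates for gradients of resolvents}\label{sec:maximal}

On a doubling space one would dominate $D_jg$ by a Hardy-Littlewood maximal function of $g$.
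The three lemmas below take the place of that bound.
In this section the constants $c$ are absolute.

\begin{lemma}\label{lem:sparse}
Let $\mu(F)<\infty$, $0<\delta\le1$, and $F':=F\cap\{R_j\ONE_F\le\delta\}$.
Then $R_j\ONE_{F'}\le\delta$ on $M$, and
$$
\|D_jg\|_\infty\le3K\sqrt\delta\quad\hbox{whenever}\quad|g|\le\ONE_{F'}.
$$
\end{lemma}

\begin{proof}
The function $w:=R_j\ONE_{F'}$ satisfies $w\le R_j\ONE_F\le\delta$ on $F'$.
Testing the equation $w+4^{-j}Lw=\ONE_{F'}$ with $(w-\delta)_+$ gives
$$
\int_Mw(w-\delta)_+d\mu+4^{-j}\|\nabla(w-\delta)_+\|_2^2=0.
$$
Thus $w\le\delta$.

Now let $v:=R_jg$. Then $|v|\le\delta$ and $4^{-j}|Lv|=|g-v|\le2$.
With $t:=4^{-j}\delta$ we have $v=(I+tL)^{-1}(v+tLv)$ and $|v+tLv|\le3\delta$.
By \eqref{G}, $|\nabla v|\le3K2^j\sqrt\delta$.
\end{proof}

\begin{lemma}\label{lem:off}
Let $\mu(F)<\infty$, $0<\eps<\delta\le1$, and $|g_j|\le\ONE_F$ for all $j$. Then
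$$
\mu\Big(\bigcup_j\big\{R_j\ONE_F\le\eps,\ D_jg_j>4K\sqrt\delta\big\}\Big)
\le\frac{c\,\mu(F)}{\delta\log^2(\delta/\eps)}.
$$
\end{lemma}

\begin{proof}
Put $\Theta_j:=R_j\ONE_F$, $\ell:=\log(\delta/\eps)$, and $v_j:=R_j(g_j\ONE_{\{\Theta_j>\delta\}})$.
Then $|v_j|\le\Theta_j$, and by Lemma~\ref{lem:sparse}
\begin{equation}\label{split}
D_jg_j\le3K\sqrt\delta+2^{-j}|\nabla v_j|.
\end{equation}
Let $\eta_j:=1\wedge\big(\ell^{-1}\log(\delta/\Theta_j)\big)_+$.
This function equals $1$ on $\{\Theta_j\le\eps\}$ and $0$ on $\{\Theta_j\ge\delta\}$.
Moreover, $1-\eta_j\in\cF$ and $\Theta_j|\nabla\eta_j|\le\ell^{-1}|\nabla\Theta_j|$.
Since $v_j+4^{-j}Lv_j$ vanishes where $\eta_j\ne0$, testing with $\eta_j^2\bar v_j$ yields
$$
\int_M\eta_j^2|\nabla v_j|^2d\mu\le2\int_M\eta_j|\nabla v_j|\,|v_j||\nabla\eta_j|\,d\mu.
$$
Therefore $\|\eta_j\nabla v_j\|_2\le2\ell^{-1}\|\nabla\Theta_j\|_2$, and by \eqref{D-2}
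$$
\sum_j\int_{\{\Theta_j\le\eps\}}4^{-j}|\nabla v_j|^2d\mu
\le4\ell^{-2}\sum_j\|D_j\ONE_F\|_2^2\le c\ell^{-2}\mu(F).
$$
The claim follows from \eqref{split}, Chebyshev's inequality, and $K\ge1$.
\end{proof}

\begin{lemma}\label{lem:max}
Suppose $g_j\in L^2$ and $|g_j|\le H$ for all $j$. Then for any $\sigma>0$
$$
\mu\Big\{\sup_jD_jg_j>11K\sigma\Big\}\le c\int_{\{H>\sigma\}}(H/\sigma)^3d\mu.
$$
\end{lemma}

\begin{proof}
We may assume that $\sigma=1$ and that the integral is finite.
For $k\ge1$ let $F_k:=\{2^{k-1}<H\le2^k\}$ and $g_{jk}:=2^{-k}g_j\ONE_{F_k}$.
Apply Lemma~\ref{lem:off} to $F_k$ with $\delta=8^{-k}$ and $\eps=\delta/2$,
and bound the measure of $\{\cM\ONE_{F_k}>\eps\}$ by \eqref{max}.
It follows that
$$
\sup_jD_jg_{jk}\le4K2^{-3k/2}
$$
outside a set of measure at most $c8^k\mu(F_k)$.
These measures add up to at most $c\int_{\{H>1\}}H^3d\mu$.
Outside the union of the exceptional sets,
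$$
D_jg_j\le D_j(g_j\ONE_{\{H\le1\}})+\sum_{k\ge1}2^kD_jg_{jk}
\le K+4K\sum_{k\ge1}2^{-k/2}\le11K.\qedhere
$$
\end{proof}

\section{Riesz transforms in the inhomogeneous case}\label{sec:inhom}

\begin{theorem}\label{thm:inhom}
Assume Conditions I and II with $T<\infty$, and let $2\le p<\infty$. Then
\begin{equation}\label{riesz-inhom}
\|\nabla(L+T^{-1})^{-1/2}f\|_p\le c\|f\|_p,\qquad f\in L^2\cap L^p,
\end{equation}
where $c$ depends only on $p$ and $K$.
\end{theorem}

The proof is completed in \S\ref{subsec:completion}.
It rests on two inequalities, in opposite directions, between $|\nabla u|$
and the maximal gradient of the regularizations $R_ju$.
Recall that $T=1$.
We fix $q>6$. In this section $c$ depends only on $q$ and $K$,
and any further dependence is shown by a subscript.

\subsection{Decomposition into scales}

Let $f\in L^2\cap L^\infty$ be real and let $u:=(I+L)^{-1/2}f$.
The operator $(I+L)^{-1/2}$ is an average of the operators $e^{-sL}$, so it is a contraction on every $L^r$.
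For the time being we assume in addition that $u\in D(L)$ and $Lu\in L^\infty$. Define
$$
w_j:=R_ju,\qquad \psi_j:=u-w_j,\qquad d_j:=w_{j+1}-w_j,\qquad h_j:=2^{-j}Lw_j.
$$
From $w_j+4^{-j}Lw_j=u$ we obtain
\begin{equation}\label{identities}
\psi_j=2^{-j}h_j,\qquad Ld_j=2^{j+1}h_{j+1}-2^jh_j,\qquad |\nabla d_j|=\tfrac32D_jh_{j+1}.
\end{equation}
The last identity holds because $(I+4^{-j}L)d_j=3\psi_{j+1}$.
The two functions to be compared are
$$
N:=\sup_j|\nabla w_j|\quad\hbox{and}\quad
G:=|\nabla w_0|+\sup_j|\nabla d_j|+\Big(\sum_jh_j^2\Big)^{1/2}.
$$
Since $\|h_j\|_r\le2^{-j}\|Lu\|_r$, the series $\sum_j|\nabla d_j|$ converges in $L^2$ and in $L^\infty$.
Consequently,
\begin{equation}\label{apriori}
N\in L^2\cap L^\infty\subset L^q,\qquad|\nabla u|\le N.
\end{equation}

We claim that
\begin{equation}\label{G-bound}
\|G\|_q\le c\|f\|_q.
\end{equation}
Indeed, $h_j=m_j(L)f$ with $m_j(z)=2^{-j}z(1+4^{-j}z)^{-1}(1+z)^{-1/2}$.
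The sum $\sum_j|m_j(z)|$ is bounded in the sector $|\arg z|<3\pi/4$.
By \eqref{mult} and Khintchine's inequality, $\|(\sum_jh_j^2)^{1/2}\|_q\le c\|f\|_q$.
Next, \eqref{D-q} and \eqref{identities} give
$$
\Big\|\sup_j|\nabla d_j|\Big\|_q^q\le\sum_j\|\nabla d_j\|_q^q\le c\sum_j\|h_j\|_q^q
\le c\Big\|\Big(\sum_jh_j^2\Big)^{1/2}\Big\|_q^q.
$$
Finally, $\|\nabla w_0\|_q=\|D_0u\|_q\le c\|f\|_q$.

\subsection{A substitute for the Poincar\'e inequality}

For $\lambda>0$ we write
$$
E_j:=\{|\nabla w_j|>\lambda\}.
$$
The next lemma shows that, up to a controlled exceptional set,
the values of $|\nabla w_j|$ far above $\lambda$ are produced by a bounded source supported on $E_j$.

\begin{lemma}\label{lem:wrap}
Let $B\ge2$ and $\lambda>0$.
There exist functions $g_j$ with $|g_j|\le\ONE_{E_j}$ and a set $Z_\lambda$ such that
\begin{equation}\label{wrap}
|\nabla w_j|\le44K\lambda+B^2\lambda D_jg_j\quad\hbox{on } M\setminus Z_\lambda,\quad j\ge0.
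\end{equation}
Here $\mu(Z_\lambda)\le z(\lambda)$, where $z$ is a function satisfying
\begin{equation}\label{Z}
\int_0^\infty\lambda^{q-1}z(\lambda)\,d\lambda\le c\big(\|G\|_q^q+B^{6-q}\|N\|_q^q\big).
\end{equation}
\end{lemma}

\begin{proof}
Set
$$
\theta_j:=\exp(i2^jw_j/\lambda),\qquad v_j:=2^{-j}\lambda(\theta_j-1).
$$
By the chain rule $|\nabla v_j|=|\nabla w_j|$.
By \eqref{chain} we have $v_j\in D(L)$ and
$$
b_j:=2^j(v_j+4^{-j}Lv_j)=\lambda(\theta_j-1)+i\theta_jh_j+\lambda^{-1}\theta_j|\nabla w_j|^2.
$$
Thus $v_j=2^{-j}R_jb_j$, and therefore
\begin{equation}\label{wrap-id}
|\nabla w_j|=D_jb_j.
\end{equation}
Define
$$
g_j:=(B\lambda)^{-2}\theta_j|\nabla w_j|^2\,\ONE_{\{\lambda<|\nabla w_j|\le B\lambda\}}.
$$
Then $|g_j|\le\ONE_{E_j}$ and
$$
|b_j-B^2\lambda g_j|\le H:=3\lambda+G+\lambda^{-1}N^2\ONE_{\{N>B\lambda\}}.
$$
Let $Z_\lambda:=\{\sup_jD_j(b_j-B^2\lambda g_j)>44K\lambda\}$.
Now \eqref{wrap} follows from \eqref{wrap-id}.
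If $H>4\lambda$, then $G>\lambda$ or $N>B\lambda$.
Hence Lemma~\ref{lem:max} with $\sigma=4\lambda$ gives
$$
\mu(Z_\lambda)\le z(\lambda):=c\int_{\{G>\lambda\}}(G/\lambda)^3d\mu+c\int_{\{N>B\lambda\}}(N/\lambda)^6d\mu.
$$
Since $q>6$, Fubini's theorem yields \eqref{Z}.
\end{proof}

In the next two subsections we use the cutoff function $\chi(s):=1\wedge(s-1)_+$.

\subsection{Estimate of the maximal gradient}

\begin{lemma}\label{lem:A}
We have $\|N\|_q\le c\big(\|\nabla u\|_q+\|G\|_q\big)$.
\end{lemma}

\begin{proof}
Fix $B\ge2$ and put $\delta:=B^{-4}$. For $\lambda>0$ let
$$
\Theta_j:=R_j\ONE_{E_j},\qquad U_\lambda:=\Big\{\sup_j\Theta_j>\delta\Big\}.
$$
We split the function $g_j$ of Lemma~\ref{lem:wrap} into two parts.
By Lemma~\ref{lem:sparse},
$B^2D_j(g_j\ONE_{\{\Theta_j\le\delta\}})\le3K$.
The functions $B^2g_j\ONE_{\{\Theta_j>\delta\}}$ are all dominated by $B^2\ONE_{U_\lambda}$,
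so Lemma~\ref{lem:max} applies to them with $\sigma=1$.
Together with \eqref{wrap} this gives
\begin{equation}\label{N-U}
\mu\{N>58K\lambda\}\le z(\lambda)+cB^6\mu(U_\lambda).
\end{equation}

To estimate $\mu(U_\lambda)$, let $\eta_j:=\chi(4\Theta_j/\delta)$.
Then $2^{-j}|\nabla\eta_j|\le4K/\delta$ by \eqref{D-q}.
As $\Theta_j\le\cM N/\lambda$, the function $\eta_j$ vanishes outside
$$
\Omega_\lambda:=\{\cM N>\delta\lambda/4\}.
$$
We have $\eta_j=1$ on $\{\Theta_j\ge\delta/2\}$,
and $R_j\ONE_{E_j\cap\{\Theta_j\le\delta/2\}}\le\delta/2$ by Lemma~\ref{lem:sparse}. Therefore
\begin{equation}\label{lower}
R_j(\eta_j^2|\nabla w_j|^2)>\delta\lambda^2/2\quad\hbox{on } \{\Theta_j>\delta\}.
\end{equation}

For an upper bound we introduce
$$
y_j:=\Gamma(w_j,\eta_j^2\psi_j)-\eta_j^2\psi_jLw_j\in L^2,
$$
which plays the role of the divergence of $\eta_j^2\psi_j\nabla w_j$.
From $u=w_j+\psi_j$ we get $|\nabla w_j|^2\le|\nabla u|^2-2\Gamma(w_j,\psi_j)$.
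Since $\psi_jLw_j=h_j^2\ge0$,
$$
-2\eta_j^2\Gamma(w_j,\psi_j)\le-2y_j+4\eta_j\psi_j\Gamma(\eta_j,w_j)
\le-2y_j+\tfrac12\eta_j^2|\nabla w_j|^2+8\psi_j^2|\nabla\eta_j|^2.
$$
Also $|\psi_j||\nabla\eta_j|\le4KG/\delta$. Hence
\begin{equation}\label{upper}
\eta_j^2|\nabla w_j|^2\le W-4y_j,\qquad W:=2|\nabla u|^2+256K^2\delta^{-2}G^2.
\end{equation}

By the Leibniz rule, for $\xi\in\cF\cap L^\infty$,
$$
\int_M\xi y_j\,d\mu=-\int_M\eta_j^2\psi_j\Gamma(w_j,\xi)\,d\mu.
$$
Take $\xi=R_j\phi$ with $\phi\in L^2\cap L^\infty$, and use $\|\nabla R_j\phi\|_2\le2^j\|\phi\|_2$.
We find $\|R_jy_j\|_2\le\|\eta_jh_jN\|_2$, and so
\begin{equation}\label{y}
\sum_j\|R_jy_j\|_2^2\le\int_{\Omega_\lambda}G^2N^2d\mu.
\end{equation}

Apply $R_j$ to \eqref{upper} and compare with \eqref{lower}.
At each point of $U_\lambda$ either $\cM W>\delta\lambda^2/4$, or $|R_jy_j|>\delta\lambda^2/16$ for some $j$.
By \eqref{y},
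$$
\mu(U_\lambda)\le\mu\{\cM W>\delta\lambda^2/4\}+c_B\lambda^{-4}\int_{\Omega_\lambda}G^2N^2d\mu.
$$
Insert this in \eqref{N-U}, multiply by $\lambda^{q-1}$, and integrate over $\lambda>0$.
The last term contributes $c_B\int(\cM N)^{q-4}N^2G^2d\mu$.
From \eqref{Z}, \eqref{max}, and H\"older's inequality we obtain
$$
\|N\|_q^q\le cB^{6-q}\|N\|_q^q+c_B\big(\|\nabla u\|_q^q+\|G\|_q^q+\|G\|_q^2\|N\|_q^{q-2}\big).
$$
Choose $B$ so that $cB^{6-q}\le1/2$.
As $\|N\|_q<\infty$ by \eqref{apriori}, Young's inequality completes the proof.
\end{proof}

\subsection{Estimate of the gradient}

We first localize the energy of the high frequency part of $u$.

\begin{lemma}\label{lem:energy}
If $\eta\in\cF$ and $0\le\eta\le1$, then for every $j$
$$
\int_M\eta^2|\nabla\psi_j|^2d\mu\le8\int_M\big(\eta^2+2^{-j}\eta|\nabla\eta|\big)G^2d\mu.
$$
\end{lemma}

\begin{proof}
Let $\sigma_i:=\psi_i+\psi_{i+1}$.
Then $|\nabla\psi_i|^2-|\nabla\psi_{i+1}|^2=\Gamma(d_i,\sigma_i)$, and $\psi_i\to0$ in $\cF$. Hence
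$$
\int_M\eta^2|\nabla\psi_j|^2d\mu=\sum_{i\ge j}\int_M\eta^2\Gamma(d_i,\sigma_i)\,d\mu
=\sum_{i\ge j}\int_M\big(\eta^2\sigma_iLd_i-2\eta\sigma_i\Gamma(\eta,d_i)\big)d\mu.
$$
By \eqref{identities}, $|\sigma_iLd_i|\le2(|h_i|+|h_{i+1}|)^2$ and $|\sigma_i||\nabla d_i|\le2^{1-i}G^2$.
Summing over $i\ge j$ gives the claim.
\end{proof}

\begin{lemma}\label{lem:B}
For every $\kappa>0$ we have $\|\nabla u\|_q\le\kappa\|N\|_q+c_\kappa\|G\|_q$.
\end{lemma}

\begin{proof}
Fix $B\ge2$, put $\delta:=B^{-4}$, and let $0<\eps<\delta/2$. For $\lambda>0$ we now set
$$
E:=\{N>\lambda\},\qquad\Theta_j:=R_j\ONE_E.
$$
The functions $g_j$ of Lemma~\ref{lem:wrap} satisfy $|g_j|\le\ONE_E$.
By \eqref{wrap} and Lemma~\ref{lem:off}, there is a set $Y_\lambda$ with
\begin{equation}\label{Y}
\mu(Y_\lambda)\le z(\lambda)+\frac{cB^4}{\log^2(\delta/(2\eps))}\,\mu(E),
\end{equation}
such that outside $Y_\lambda$, for every $j$,
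\begin{equation}\label{above}
\Theta_j\le2\eps\quad\Longrightarrow\quad|\nabla w_j|\le48K\lambda.
\end{equation}
It is essential that the constant in \eqref{above} depends neither on $B$ nor on $\eps$.

Define the stopping scale $\rho$ and its truncations by
$$
\rho:=\sup_j2^{-j}\chi(\Theta_j/\eps),\qquad\rho_n:=\max_{j\le n}2^{-j}\chi(\Theta_j/\eps).
$$
Then $0\le\rho\le1$, $\rho_n\in\cF$, and $|\nabla\rho_n|\le K/\eps$ by \eqref{D-q}.
Since $\Theta_j\to\ONE_E$ in $L^2$ and $\Theta_j\le\cM N/\lambda$,
$$
E\subset\{\rho>0\}\subset\{\cM N>\eps\lambda\}.
$$
Let $\vartheta$ be the piecewise linear function that equals $1$ on $[1/2,1]$,
vanishes outside $(1/4,2)$, and is linear on the two remaining intervals. Put
$$
\eta_j:=\vartheta(2^j\rho)=\vartheta(2^j\rho_{j+2}).
$$
Then $\eta_j\in\cF$ and $2^{-j}|\nabla\eta_j|\le4K/\eps$.
At each point at most three of the $\eta_j$ are nonzero. By Lemma~\ref{lem:energy},
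\begin{equation}\label{below}
\sum_j\int_M\eta_j^2|\nabla\psi_j|^2d\mu\le c_\eps\int_{\{\cM N>\eps\lambda\}}G^2d\mu.
\end{equation}

Consider a point $x\notin Y_\lambda$ at which $|\nabla u|>49K\lambda$ and $G\le\lambda$.
Then $x\in E$ by \eqref{apriori}, so $\rho(x)>0$.

{\em Case 1:} $\rho(x)=1$.
Here $\eta_0(x)=1$ and $|\nabla w_0|\le G\le\lambda$, hence $|\nabla\psi_0|>\lambda$ at $x$.

{\em Case 2:} $2^{-j-1}\le\rho(x)<2^{-j}$ for some $j\ge0$.
Here $\eta_j(x)=1$ and $\chi(\Theta_j(x)/\eps)<1$, that is, $\Theta_j(x)<2\eps$.
By \eqref{above}, $|\nabla\psi_j|>\lambda$ at $x$.

In both cases $\sum_j\eta_j^2|\nabla\psi_j|^2>\lambda^2$ at $x$. Therefore, by \eqref{below},
$$
\mu\{|\nabla u|>49K\lambda\}\le\mu(Y_\lambda)+\mu\{G>\lambda\}
+c_\eps\lambda^{-2}\int_{\{\cM N>\eps\lambda\}}G^2d\mu.
$$
Use \eqref{Y}, multiply by $\lambda^{q-1}$, and integrate.
By \eqref{Z}, \eqref{max}, and H\"older's inequality,
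$$
\|\nabla u\|_q^q\le c\Big(B^{6-q}+\frac{B^4}{\log^2(\delta/(2\eps))}\Big)\|N\|_q^q
+c\|G\|_q^q+c_\eps\|G\|_q^2\|N\|_q^{q-2}.
$$
Choose first $B$ large and then $\eps$ small, so that the coefficient of $\|N\|_q^q$ is at most $\kappa^q/2$.
Young's inequality applied to the last term finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:inhom}}\label{subsec:completion}

Insert Lemma~\ref{lem:B} in Lemma~\ref{lem:A} and take $\kappa$ small.
Since $\|N\|_q<\infty$, we get $\|N\|_q\le c\|G\|_q$. By \eqref{apriori} and \eqref{G-bound},
\begin{equation}\label{final}
\|\nabla(I+L)^{-1/2}f\|_q\le c\|f\|_q.
\end{equation}

Now let $f\in L^2\cap L^q$ be any real function and put $f_n:=R_n(f\ONE_{\{|f|\le n\}})$.
Each $f_n$ satisfies the assumptions made above, $\|f_n\|_q\le\|f\|_q$, and $f_n\to f$ in $L^2$.
Hence $|\nabla(I+L)^{-1/2}f_n|\to|\nabla(I+L)^{-1/2}f|$ in $L^2$,
and \eqref{final} holds for $f$ by Fatou's lemma.
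A complex $f$ is split into real and imaginary parts.

The sublinear operator $f\mapsto|\nabla(I+L)^{-1/2}f|$ is a contraction on $L^2$, and $q>6$ was arbitrary.
The Marcinkiewicz theorem gives \eqref{riesz-inhom} for $T=1$ and all $2\le p<\infty$.
Applying this to the form $T\cE$ we obtain the general case.
\qed

\section{Riesz transforms in the homogeneous case}\label{sec:hom}

\begin{theorem}\label{thm:hom}
Assume Conditions I and II with $T=\infty$.
This holds, in particular, on any complete Riemannian manifold satisfying $(G_\infty)$ for all $t>0$.
Let $2\le p<\infty$ and $1/p+1/p'=1$. Then for every $u\in\cF$
$$
\|\nabla u\|_p\le c\|L^{1/2}u\|_p\quad\hbox{and}\quad\|L^{1/2}u\|_{p'}\le c\|\nabla u\|_{p'},
$$
where $c$ depends only on $p$ and $K$.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:inhom} applies with $T=1/\omega$ for every $\omega>0$, with a constant independent of $\omega$.
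Let $f:=L^{1/2}u$. Since $f$ is orthogonal to the kernel of $L$,
we have $L^{1/2}(L+\omega)^{-1/2}f\to f$ in $L^2$ as $\omega\to0$.
Thus $u_\omega:=(L+\omega)^{-1/2}f$ satisfies $\|\nabla(u-u_\omega)\|_2\to0$.
The first inequality follows from $\|\nabla u_\omega\|_p\le c\|f\|_p$ and Fatou's lemma.
For $\phi\in L^2\cap L^p$,
$$
\Big|\int_Mf\phi\,d\mu\Big|=\lim_{\omega\to0}\big|\cE\big(u,(L+\omega)^{-1/2}\phi\big)\big|
\le c\|\nabla u\|_{p'}\|\phi\|_p,
$$
which proves the second.
\end{proof}

\begin{remark}
We indicate how Theorem~\ref{thm:hom} relates to the known results.

$(a)$ Under non-negative Ricci or Bakry-\'Emery curvature, $(G_\infty)$ holds with an absolute constant \cite{BGL}.
We thus recover, without its explicit constants, the dimension free theorem of Bakry \cite{Ba} for $p\ge2$.

$(b)$ Suppose the operator $L$ in the setting of \cite{GKKP2} satisfies Condition I
and its heat kernel has the Gaussian gradient bound, the Lipschitz form of the H\"older condition there.
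Then $(G_\infty)$ holds, and the embedding of $\dot F^1_{p2}(L)$ in the Sobolev space is the theorem of \cite{ACDH}.
Theorem~\ref{thm:hom} shows that only the integrated gradient bound matters.

$(c)$ Let $L$ be a left-invariant sub-Laplacian on a Lie group with right Haar measure, and let $k_t$ be its heat kernel.
Then $(G_\infty)$ follows from $\|\nabla k_t\|_1\le ct^{-1/2}$.
For the $ax+b$ groups and the rank one solvable extensions of stratified groups this estimate is proved in \cite{HS,MOV}.
Theorem~\ref{thm:hom} therefore contains the results of \cite{Ma,MP} for $p>2$.
\end{remark}

\section{Riesz transforms on the group Sol}\label{sec:Sol}

The group $\Sol$ is $\R^3$ with the left-invariant metric $ds^2+e^{-2s}dx^2+e^{2s}dy^2$.
Its volume is the Lebesgue measure and its Laplacian is
$$
L=-\big(\partial_s^2+e^{2s}\partial_x^2+e^{-2s}\partial_y^2\big).
$$
It has exponential volume growth and negative Ricci curvature in the direction $\partial_s$.
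Being amenable and unimodular, it has no spectral gap.

\begin{theorem}\label{thm:Sol}
On $\Sol$, estimate \eqref{G} holds with $T=\infty$.
Consequently, the Riesz transform on $\Sol$ is bounded on $L^p$ for $2\le p<\infty$.
\end{theorem}

We use the diffusion generated by $-L$.
Its first coordinate is a Brownian motion $\beta$ with generator $\partial_s^2$.
Given $\beta$, the other two coordinates are independent Gaussian martingales
with variances $2\int_0^ve^{\pm2\beta_r}dr$ at time $v$.
We write $\bE_s$ and $\bP_s$ when the starting point is $(s,0,0)$.
Let $\zeta$ be an independent exponential time with mean $t$, and put
$$
A_\pm:=2\int_0^\zeta e^{\pm2\beta_r}dr.
$$
Denote by $\gamma_A$ the centered Gaussian density with variance $A$.
Then $u:=(I+tL)^{-1}g$ is given by
\begin{equation}\label{rep}
u(s,x,y)=\bE_s\int_{\R^2}g(\beta_\zeta,x',y')\gamma_{A_+}(x'-x)\gamma_{A_-}(y'-y)\,dx'dy'.
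\end{equation}
Finally, let $\tau$ be the first time $\beta$ reaches $1$,
and let $(1,X,Y)$ be the position of the diffusion at time $\tau$.
The following lemma is proved in the appendix.

\begin{lemma}\label{lem:BM}
For $|s|\le1$, $t\ge1$, and $a>0$,
\begin{align}
&\bE_sA_\pm^{-1/2}\le ct^{-1/2},\label{BM1}\\
&\bE_s\big(1\wedge a(A_++A_-)^{-1/2}\big)\le ct^{-1}\log^2(e+a),\label{BM2}\\
&\bE_s(1-e^{-\tau/t})\le2t^{-1/2},\qquad\bE_sX^2\le c,\qquad
\bP_s\{\log(e+|Y|)>a\}\le c/a.\label{BM3}
\end{align}
\end{lemma}

\noindent
{\em Proof of Theorem~\ref{thm:Sol}.}
Let $|g|\le1$ and $u:=(I+tL)^{-1}g$, so that $|u|\le1$ and $|Lu|\le2/t$.
Since $\Sol$ is homogeneous, it suffices to bound $|\nabla u(0)|$.
The interior gradient estimate for elliptic equations gives, for $0<r\le1$,
$$
|\nabla u(0)|\le c\Big(r^{-1}\mathop{\rm osc}_{[-r,r]^3}u+r/t\Big).
$$
For $t\le1$ we take $r=\sqrt t$ and are done.
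For $t\ge1$ it remains to prove that the oscillation of $u$ on $[-1,1]^3$ is at most $ct^{-1/2}$.

The isometry $(s,x,y)\mapsto(-s,y,x)$ preserves this cube
and exchanges the regions $\{|x|\le|y|\}$ and $\{|y|\le|x|\}$.
By linearity we may therefore assume that $g$ is supported in $\{|x|\le|y|\}$.

Since $\|\gamma_A'\|_1\le A^{-1/2}$, it follows from \eqref{rep} and \eqref{BM1} that,
for $|s|\le1$, the function $u(s,\cdot,\cdot)$ is Lipschitz on $\R^2$ with constant $ct^{-1/2}$.
So it is enough to compare $u(s,0,0)$ with $u(1,0,0)$.
By the strong Markov property,
$$
|u(s,0,0)-\bE_su(1,X,Y)|\le2\bE_s(1-e^{-\tau/t}).
$$
With \eqref{BM3} and the Lipschitz bound in $x$ this gives
\begin{equation}\label{step1}
|u(s,0,0)-\bE_su(1,0,Y)|\le ct^{-1/2}.
\end{equation}

Let $b\in\R$. Integrating first in $x'$ in \eqref{rep} and using the support of $g$,
we get $|u(1,0,b)-u(1,0,0)|\le\bE_1J$, where
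$$
J:=\int_\R\big(1\wedge|y|A_+^{-1/2}\big)\,|\gamma_{A_-}(y-b)-\gamma_{A_-}(y)|\,dy.
$$
Clearly $J\le2\wedge|b|A_-^{-1/2}$.
For any $A$ the derivative of $y\gamma_A(y)$ has $L^1$ norm at most $2$, whence
$$
\int_\R|y|\,|\gamma_A(y-b)-\gamma_A(y)|\,dy
\le|b|+\int_\R|(y-b)\gamma_A(y-b)-y\gamma_A(y)|\,dy\le3|b|.
$$
Thus also $J\le3|b|A_+^{-1/2}$, and so $J\le c\big(1\wedge|b|(A_++A_-)^{-1/2}\big)$.
By \eqref{BM2},
$$
|u(1,0,b)-u(1,0,0)|\le c\big(1\wedge t^{-1}\log^2(e+|b|)\big).
$$
We take $b=Y$ and use the tail bound in \eqref{BM3}:
$$
\bE_s|u(1,0,Y)-u(1,0,0)|\le c\int_0^{\sqrt t}\frac at\,\bP_s\{\log(e+|Y|)>a\}\,da\le ct^{-1/2}.
$$
Together with \eqref{step1} this proves \eqref{G}.
The second assertion follows from Theorem~\ref{thm:hom}.
\qed

\section{Appendix}\label{sec:appendix}

\subsection{Proof of Lemma~\ref{lem:BM}}

Moving the starting point from $0$ to $s$ multiplies $A_\pm$ by $e^{\pm2s}$.
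Hence in \eqref{BM1} and \eqref{BM2} we may take $s=0$.

Bougerol's identity \cite{Bo} states that, for independent standard Brownian motions $B$ and $W$ and fixed $v>0$,
the variables $\sinh B_v$ and $W\big(\int_0^ve^{2B_r}dr\big)$ have the same law.
Comparing their densities at the origin gives
$$
\bE\Big(\int_0^ve^{2B_r}dr\Big)^{-1/2}=v^{-1/2}.
$$
As $\beta_r=B_{2r}$ in law, $\bE_0A_\pm^{-1/2}=\bE(2\zeta)^{-1/2}=(\pi/(2t))^{1/2}$. This is \eqref{BM1}.

For \eqref{BM2} put $A:=A_++A_-$.
Let $0<\xi\le1$, $\ell:=\log(1/\xi)$, and $V(s):=\xi^2e^{2|s|}$.
Then $\xi^2A/2\ge\int_0^\zeta V(\beta_r)dr$, and $V(s)\ge1$ for $|s|\ge\ell$.
The function
$$
\Psi(s):=\begin{cases}
1+\ell+(\ell^2-s^2)/2,&|s|\le\ell,\\
1+\ell e^{\ell-|s|},&|s|\ge\ell,
\end{cases}
$$
is positive, bounded, $C^1$, and piecewise $C^2$, and it satisfies $-\Psi''+V\Psi\ge1$.
By It\^o's formula,
$$
\bE_0e^{-\xi^2A/2}\le\frac1t\,\bE_0\int_0^\infty\exp\Big(-\int_0^vV(\beta_r)dr\Big)dv
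\le\frac{\Psi(0)}t\le\frac{(1+\ell)^2}t.
$$
For $a\ge1$ we now get \eqref{BM2} from the inequality
$$
1\wedge aA^{-1/2}\le ca\int_0^{1/a}e^{-\xi^2A/2}d\xi.
$$
The case $a<1$ follows from the case $a=1$.

The first estimate in \eqref{BM3} is a consequence of $\bE_se^{-\tau/t}=e^{-(1-s)/\sqrt t}$.
The processes $e^{\pm2\beta_v}-4\int_0^ve^{\pm2\beta_r}dr$ are martingales.
Optional stopping gives
$$
\bE_sX^2=2\bE_s\int_0^\tau e^{2\beta_r}dr\le e^2/2.
$$
Finally, let $n\ge1$ and let $\tau'$ be the first time $\beta$ reaches $-n-1$.
Then $\bP_s\{\tau'<\tau\}\le2/n$.
By optional stopping again, the $y$-coordinate at time $\tau\wedge\tau'$ has second moment at most $e^{2n+2}/2$.
Therefore,
$$
\bP_s\{|Y|>e^{2n}\}\le2/n+e^{2-2n}/2\le c/n,
$$
which implies the last estimate in \eqref{BM3}.
\qed

\end{document}
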